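\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\Rcal}{\mathcal{R}}
\newcommand{\Vcal}{\mathcal{V}}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\kl}{kl}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Bin}{Bin}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{Confidence sequences characterize best-arm identification\\
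in every model, with applications to quantiles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that best-arm identification is, up to universal constant factors,
exactly as hard as sequential testing on a single data stream. The result holds
for any class of reward distributions, any real-valued criterion for ranking
them, any error probability $\delta\le 1/10$, and any instance with a unique
correct answer. The optimal expected sample size, averaged over relabelings of
the arms, is of the same order as the least total time in which a lower
confidence sequence on the best arm and one upper confidence sequence, used on
each of the other arms, separate them at a common threshold. Both sequences have
level $\delta$, with no correction for the number of arms. For unit-variance
Gaussian arms this recovers the recently proved gap-entropy formula. The main
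step is a direct-sum theorem which turns any symmetric, adaptive, many-sample
procedure into a one-sample test. As an application, we give an algorithm for
finding an arm with an approximately best quantile, and a lower bound which
matches it in the gaps, the number of arms, the error probability and the
quantile level, up to an additive iterated-logarithm term for a single arm.
\end{abstract}

\section{Introduction}\label{sec:intro}

A standard way to find the best of $K$ distributions is to maintain a
\emph{confidence sequence} for each of them, that is, a sequence of intervals
valid at all sample sizes at once, and to stop when the lower bound for one arm
meets the upper bounds for all the others. This recipe needs nothing beyond
one-sample inference, so it applies equally to means, quantiles and risk
measures, in parametric and nonparametric models. \citet{HR22} used it to select
an arm with an approximately best quantile. Their sample complexity bound
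exceeds the known lower bounds by a factor of about $\log K$, and they posed the
problem of finding bounds that match.

Behind that problem lies a more basic one: is anything lost by treating the arms
separately? A general algorithm may pool evidence, compare arms with each other,
and use what it has seen on one arm to decide how another should be tested. The
limit $\delta\to0$ on a fixed instance does not answer the question, because it
hides the cost of learning which test each arm needs and how long it should run.
When $K$ is large, this cost can dominate. Determining it for unit-variance
Gaussian arms was the gap-entropy conjecture of \citet{CL16}, which stood for
ten years until the work of \citet{AKL26} and \citet{YZZ26}.

We prove that, in every model, only a constant factor is lost. Let arm $1$ be
the unique correct answer for the instance $\nu=(\nu_1,\dots,\nu_K)$. Let
$\Lcal(\nu,\delta)$ be the least expected sample size on $\nu$, averaged over
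relabelings, among algorithms which err with probability at most $\delta$ on
every instance. Theorem~\ref{th:main} states that
\begin{equation}\label{eq:intro_main}
\Lcal(\nu,\delta)\asymp
\inf_{x,\,(L_t),\,(U_t)}\Big\{\E_{\nu_1}\inf\{t:L_t\ge x\}
+\sum_{j=2}^K\E_{\nu_j}\inf\{t:U_t\le x\}\Big\}.
\end{equation}
Here $x$ is a threshold, $(L_t)$ and $(U_t)$ are one-sample lower and upper
$(1-\delta)$-confidence sequences, and $(U_t)$ must stay above $x$ on the best
arm with probability at least $9/10$. The equivalence has the following features.
\begin{enumerate}
\item[(F1)] \textbf{No assumptions on the model}: the sample space, the class of
distributions and the ranking functional are arbitrary. We need no domination,
convexity, continuity or tail condition.
\item[(F2)] \textbf{Non-asymptotic and instance-wise}: the constants in
\eqref{eq:intro_main} do not depend on the model, the instance, $K$ or $\delta$.
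\item[(F3)] \textbf{No multiplicity correction}: the confidence sequences have
level $\delta$, rather than $\delta/K$.
\item[(F4)] \textbf{One source of extra cost}: the suboptimal arms interact only
in that they must share a threshold and one upper confidence sequence. Gap
entropy is the price of this sharing in the Gaussian model.
\end{enumerate}

For quantiles we also obtain explicit bounds. Suppose the goal is an
$\epsilon$-optimal $\pi$-quantile and the arms have gaps $\Delta_k$, as defined
in Section~\ref{sec:quantile}. Theorems~\ref{th:upper} and~\ref{th:lower} show
that the optimal sample complexity in terms of the gaps is of order
\begin{equation}\label{eq:intro_quantile}
\sum_{k=1}^K\frac{\pi(1-\pi)}{(\epsilon\vee\Delta_k)^2}
\Big(\log\frac1\delta+\Ent\Big),
\end{equation}
where $\Ent=O(\log\log K)$ is the entropy of the gap profile. One algorithm
attains \eqref{eq:intro_quantile} without knowing the gaps, up to an additive
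iterated-logarithm term for the single hardest arm.

These results have two limitations. Our constants are universal but very poor,
so \eqref{eq:intro_main} is a structural statement and not a numerical one. Also,
\eqref{eq:intro_main} requires a unique correct answer, and we leave open its
extension to instances with several. The quantile algorithm does cover such
instances.

\subsection{Related work}

Confidence sequences and tests of power one go back to \citet{DR67} and
\citet{R70}. For fixed $x$, the sum in \eqref{eq:intro_main} is the Bayes
sampling cost of such a test, a quantity studied for Brownian motion by
\citet{L86}. \citet{F64} showed that a test which adapts to an unknown effect
size must pay an iterated logarithm.

For means, \citet{EMM02} and \citet{MT04} gave the basic upper and lower bounds,
and \citet{KKS13} and \citet{JMNB14} gave gap-dependent bounds with no factor of
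$\log K$. The limit $\delta\to0$ is understood for exponential families
\citep{GK16} and for tail-risk measures, including quantiles \citep{AKJ21}.
\citet{DS26} obtain first-order rates in general models. \citet{SJR17} showed
that this limit can be misleading at moderate confidence.

The closest work concerns the benchmark $\Lcal$ of \citet{CL16}. \citet{CLQ17}
proved the Gaussian entropy lower bound on some sub-instance of a given
instance, by a reduction from a one-sample problem. \citet{AKL26} and
\citet{YZZ26} proved it on the instance itself, and gave single algorithms which
attain it up to a two-arm term. The upper bounds of \citet{AKL26} extend to
sub-Gaussian arms, but the lower bounds in these papers are for unit-variance
Gaussians. They shift one or two means and charge each shift to a pairwise
Kullback--Leibler divergence. Our lower bound needs a different argument, as
Section~\ref{sec:warmup} explains, and the entropy formula itself can fail in
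other models (Section~\ref{sec:quantile}).

Our upper bounds do borrow from these papers. The easy half of
Theorem~\ref{th:main} is an abstract form of the instance-wise algorithm of
\citet{AKL26}. Our quantile algorithm spends error probability in proportion to
sampling cost and is analyzed by separating hard from easy arms, as in
\citet{CLQ17} and \citet{AKL26}. Like that of \citet{YZZ26}, it pays appreciably
for the round index only when few arms remain.

Best-quantile identification was studied by \citet{SBWH15}, \citet{DS16},
\citet{NKSS21}, \citet{HR22} and \citet{LS25}. With high probability, the
algorithm of \citet{HR22} uses
\[
O\Big(\sum_k(\epsilon\vee\Delta_k)^{-2}
\log\frac{K|\log(\epsilon\vee\Delta_k)|}{\delta}\Big)
\]
samples. The lower bounds in this literature correspond to the $\log(1/\delta)$
term of \eqref{eq:intro_quantile}.

Finally, the comparison of symmetric rules with rules that treat coordinates
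separately is a theme of compound decision theory
\citep{HR55,GR09,HNW24,LH25}. Those results concern data collected
nonadaptively, and their bounds depend on the family of distributions. We allow
adaptive sampling and arbitrary families, at the price of a constant factor in
sample size. Our Lemma~\ref{lem:replace} is in the spirit of entropy proofs for
permanents \citep{R97} and of the device of revealing a random set of
coordinates to weaken dependence \citep{M08}.

\subsection{Paper outline}

Section~\ref{sec:warmup} introduces the two ideas behind the lower bound.
Section~\ref{sec:main} states the characterization, and
Section~\ref{sec:direct} states the direct-sum theorem on which it rests.
Section~\ref{sec:quantile} treats quantiles. Proofs are in
Section~\ref{sec:proofs} and Appendix~\ref{sec:additional}.

\section{Warmup: from many arms to one stream}\label{sec:warmup}

This section is motivation only. Suppose a procedure ignores the labels of its
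$m$ arms, accepts when they have distributions $P_1,\dots,P_m$, and rarely
accepts when any one arm is replaced by a member of a null hypothesis $\Hcal$.
For each $l$ we obtain a valid one-sample test of $\Hcal$: put the data stream
in the place of arm $l$ and simulate the other arms. This test has power against
$P_l$. We want a single test with power against all the $P_l$, and we cannot
afford a union bound over $l$. There are two obstacles.

\emph{Which test should be run?} Let $P_i$ be uniform on row $i$ of an
$m\times m$ grid, and let $\Hcal$ consist of the uniform distributions on
columns. Sampling each arm once and accepting when the rows are distinct has
error probability $1/m$. Yet one observation from one stream is useless, because
the $P_i$ and the nulls have the same average. Two observations suffice: the
first guesses $l$ and the second checks the guess. In general we draw $l$ from
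its posterior distribution given a preliminary sample. The guess may well be
wrong, but we show that the procedure often cannot tell. The reason is that a
random permutation has at most $\log(m^m/m!)\le m$ nats less entropy than $m$
independent labels, which is one nat per arm.

\emph{How long should it run?} The procedure may spend very different amounts on
different arms, and a one-sample test must recognize the right scale from its
own data. Suppose that the sample counts of $k$ particular arms typically fall
into $k$ prescribed disjoint windows. If we give all $k$ arms one common
distribution $P$, then by symmetry the same event has probability at most
$1/k!$. So if $P$ imitates each of these arms with probability about $p$, we
should have $p^k\lesssim1/k!$, that is, $p\lesssim1/k$. No distribution can be
mistaken for arms of many different scales.

For Gaussian means, imitation can be measured one pair of distributions at a
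time. In a rich model, $P$ may resemble a \emph{mixture} of arms while being far
from each of them, and pairwise divergences miss this. We therefore apply the
first idea at many scales at once in order to carry out the second.

\section{The complexity of best-arm identification}\label{sec:main}

Let $\Pcal$ be any set of distributions on a measurable space, and let
$\theta^-\le\theta^+$ be two real-valued functions on $\Pcal$. An instance is a
vector $\nu\in\Pcal^K$ with $K\ge2$, and arm $k$ is \emph{optimal} if
\[
\theta^+(\nu_k)\ge\max_j\theta^-(\nu_j).
\]
Taking $\theta^-=\theta^+$ gives exact identification for any functional, while
$\theta^-<\theta^+$ allows a tolerance. Arm $k$ produces i.i.d.\ observations
from $\nu_k$, independently of the other arms. All algorithms and stopping times
may be randomized. An algorithm is \emph{$\delta$-correct} if, on every
instance, the probability that it stops and outputs a nonoptimal arm is at most
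$\delta$. Writing $T$ for its total number of samples, define
\[
\Lcal(\nu,\delta):=\inf_{\delta\text{-correct algorithms}}\
\frac1{K!}\sum_{\text{permutations }\omega}\E_{\omega\nu}T .
\]
The algorithm may thus be tailored to $\nu$, but not to the labeling, and it
must be correct on all of $\Pcal^K$.

A \emph{level-$\delta$ test} of a set $\Hcal$ of distributions is a stopping
time $\tau\ge1$ for a single i.i.d.\ stream such that
$\P_R(\tau<\infty)\le\delta$ for every $R\in\Hcal$.

\begin{definition}\label{def:V}
The \emph{one-sample complexity} of $\nu$ is
\[
\Vcal(\nu,\delta):=\inf\Big\{\E_{\nu_1}\sigma+\sum_{j=2}^K\E_{\nu_j}\tau\Big\}.
\]
The infimum is over thresholds $x\in[-\infty,\infty]$, level-$\delta$ tests
$\sigma$ of $\{\theta^+<x\}$, and level-$\delta$ tests $\tau$ of
$\{\theta^->x\}$ which satisfy $\P_{\nu_1}(\tau<\infty)\le1/10$.
\end{definition}

For $\delta\le1/10$, the last condition is automatic if $x<\theta^-(\nu_1)$. In
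other cases it accounts for the cost of locating the best arm.

Definition~\ref{def:V} is the right-hand side of \eqref{eq:intro_main}. Indeed,
if $\P_R(\forall t:U_t\ge\theta^-(R))\ge1-\delta$ for all $R\in\Pcal$, then
$\inf\{t:U_t\le x\}$ is a level-$\delta$ test of $\{\theta^->x\}$. Conversely,
each such test $\tau$ arises from the confidence sequence which equals $\infty$
before $\tau$ and $x$ from then on. The same holds for $\sigma$ and lower
confidence sequences for $\theta^+$.

\begin{theorem}[Confidence sequences characterize best-arm identification]
\label{th:main}
There is a universal constant $C$ such that, for every model
$(\Pcal,\theta^-,\theta^+)$, every $\delta\in(0,1/10]$, and every instance $\nu$
whose only optimal arm is arm $1$,
\[
C^{-1}\,\Vcal(\nu,\delta)\le\Lcal(\nu,\delta)\le48\,\Vcal(\nu,\delta).
\]
\end{theorem}

The proof is in Section~\ref{sec:proof_main}. We have not required algorithms to
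stop on instances other than $\nu$, which only strengthens the lower bound. The
algorithm behind the upper bound errs with probability at most $\delta/2$. At
the cost of a factor of two, it may therefore be interleaved with any
$\delta/2$-correct algorithm that does stop elsewhere.

To see how explicit formulas follow, take a vector $c$ of positive costs and
define
\[
H:=\sum_kc_k,\qquad H_r:=\sum_{k:\,2^r\le c_k<2^{r+1}}c_k,\qquad
\Ent:=\sum_r\frac{H_r}H\log\frac H{H_r},\qquad
\Psi(c,\delta):=H\Big(\log\frac1\delta+\Ent\Big).
\]
The next result is a version for general distributions of a Gaussian lemma of
\citet{CLQ17}. We prove it in Appendix~\ref{sec:proof_entropy}.

\begin{proposition}[Cost of sharing a test]\label{prop:entropy}
Let $\tau$ be a level-$\delta$ test of $\{R\}$ with $\delta\le1/10$. If
$\KL(P_j\|R)\le1/c_j$ for all $j$, then $\sum_j\E_{P_j}\tau\ge\Psi(c,\delta)/7$.
\end{proposition}

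For example, consider arms $N(\mu_k,1)$ ranked by their means, with gaps
$\mu_1-\mu_j\le1$, and put $c_j=(\mu_1-\mu_j)^{-2}$ for $j\ge2$. A threshold of
finite cost has $x\le\mu_1$, so Proposition~\ref{prop:entropy} applies with a
mean just above $\mu_1$ and gives $\Vcal\gtrsim\Psi(c,\delta)$. For the
converse, put $x$ midway between the top two means and run, on the same data,
one one-sided likelihood ratio test of level $\delta H_r/H$ for each $r$. Thus
Theorem~\ref{th:main} contains the gap-entropy formula
$\Lcal\asymp\Psi(c,\delta)$.

\section{A direct-sum theorem for sequential tests}\label{sec:direct}

Consider a procedure which samples $m$ arms adaptively and then either accepts
or does not. Call it \emph{symmetric} if, for any fixed data sequences,
permuting the sequences among the arms permutes the sample counts accordingly
and preserves the decision, jointly in law. Any procedure becomes symmetric if
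it begins by relabeling the arms uniformly at random.

\begin{theorem}[Direct sum]\label{th:direct}
There are universal constants $\beta_0>0$ and $C$ with the following property.
Let $P_1,\dots,P_m$ be any distributions, $\Hcal$ any set of distributions, and
$\beta\le\beta_0$. Suppose a symmetric procedure takes at most $N$ samples and
\begin{enumerate}
\item[(i)] accepts $(P_1,\dots,P_m)$ with probability at least $4/5$;
\item[(ii)] accepts with probability at most $\beta$ whenever one of these arms
is replaced by a member of $\Hcal$.
\end{enumerate}
Then there is a level-$\beta$ test $\tau$ of $\Hcal$ with
$\sum_{i=1}^m\E_{P_i}\tau\le C(N+m)$.
\end{theorem}

If the arms were drawn independently from a prior, the analogous statement would
follow at once by simulating $m-1$ of them. The difficulty is that the procedure
is only promised to accept one exact multiset of distributions. To simulate the
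other arms correctly, we would need to know which $P_i$ generated our stream.
The proof in Section~\ref{sec:proof_direct} gets around this using the two ideas
of Section~\ref{sec:warmup}.

\section{Matching bounds for quantile $\epsilon$-best-arm identification}
\label{sec:quantile}

Now let $\Pcal$ consist of all distributions on $\R$. Write $F_k$ for the CDF of
arm $k$ and $Q_k(p):=\inf\{x:F_k(x)\ge p\}$, and define sample quantiles in the
same way. Fix $\pi\in(0,1)$, put $v:=\pi(1-\pi)$, and let $0\le\epsilon\le v/4$.
Following \citet{HR22}, arm $k$ is \emph{$\epsilon$-optimal} if
$Q_k(\pi+\epsilon)\ge\max_jQ_j(\pi-\epsilon)$. This is the setting of
Section~\ref{sec:main} with $\theta^\pm$ the $(\pi\pm\epsilon)$-quantiles.

\begin{definition}
A vector $\Delta\in[0,v/4]^K$ is a \emph{gap vector} for $\nu$ if, for some arm
$a$ and some $x\in\R$,
\[
F_a(x)\le\pi-\Delta_a\qquad\text{and}\qquad
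F_j(x)\ge\pi+\Delta_j\quad\text{for all }j\ne a .
\]
We write $d_k:=\epsilon\vee\Delta_k$, assume $d_k>0$, and define the costs
$c_k:=v/d_k^2$.
\end{definition}

When the $\epsilon$-optimal arm is unique, the gaps of \citet{HR22}, capped at
$v/4$, form a gap vector. When the $F_k$ are continuous, the choice
$x=\max_kQ_k(\pi)$ yields one however many arms are $\epsilon$-optimal.

Figure~\ref{fig:alg} describes our algorithm. It takes no union bound over arms.
Each level of precision receives a share of the error probability proportional
to its share of the sampling budget. The factor $t^{-8/\bar m_r}$ spreads the
cost of not knowing the budget over the active arms, so that this cost is paid
once rather than $K$ times.

\begin{figure}[t]
\hrule\smallskip
Put $\gamma=b_0\delta^2$ for a small universal constant $b_0\le1$, and
\[
w_r=v2^{-r},\qquad n(r,\alpha)=\lceil5\cdot4^rv^{-1}\log(1/\alpha)\rceil,\qquad
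M_t=\lfloor2^t/v\rfloor .
\]
In rounds $t=1,2,\dots$, perform the following steps, always with fresh samples.
\begin{enumerate}
\item \emph{Search.} Start every arm at level $0$ with index $+\infty$.
Repeatedly choose an arm of largest index and raise its level by one. If it is
the $i$th arm to reach level $r$, draw $n(r,\alpha)$ samples from it, where
$\alpha=\min\{1,i4^r/2^t\}/100$, and reset its index to their
$(\pi+w_r)$-quantile. Halt after exactly $M_t$ samples. The \emph{candidate} is
the arm which supplied a uniformly chosen one of these samples.
\item \emph{Bound.} Let $w=\sqrt{5v\log(t^2/\gamma)/M_t}$. If $w\le v/2$, draw
$M_t$ samples from the candidate and record their $(\pi+\epsilon-w)$-quantile.
Let $x_t$ be the largest value recorded in any round so far, and call its arm the
\emph{leader}. If nothing has been recorded, skip step~3.
\item \emph{Certify.} Make every arm except the leader active. At levels
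$r=1,2,\dots$, with $m_r$ arms active, put
\[
\bar m_r=\max_{q\le r}4^{q-r}m_q,\qquad
\alpha_r=\gamma\min\{1,m_r4^r/2^t\}\,t^{-8/\bar m_r}.
\]
Draw $n(r,\alpha_r)$ samples from each active arm, and remove those whose
empirical CDF at $x_t$ is at least $\pi-\epsilon+2w_r$. If no arm remains, stop
and output the leader. If a level would take this step beyond $M_t$ samples, go
to the next round instead.
\end{enumerate}
\hrule
\caption{The basic algorithm. The full algorithm runs independent copies
$i=1,2,\dots$ with error parameters $\delta2^{-i}$. Copy $i$ samples at the times
which are odd multiples of $2^{i-1}$, and the first output is returned. This
interleaving device is from \citet{CL15}.}\label{fig:alg}
\end{figure}

\begin{theorem}[Quantile upper bound]\label{th:upper}
For $\delta\le1/10$, the full algorithm of Figure~\ref{fig:alg} is
$\delta$-correct. For every instance and every gap vector of that instance,
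\[
\E T\le C\big(\Psi(c,\delta)+c_{\max}\log\log(vc_{\max})\big),
\]
where $c_{\max}=\max_kc_k\ge16/v$ and $C$ is universal.
\end{theorem}

\begin{theorem}[Quantile lower bound]\label{th:lower}
For all $\pi$, $\epsilon$, $K$ and $\Delta$ as above, there is an instance $\nu$
with gap vector $\Delta$ such that $\Lcal(\nu,\delta)\ge C^{-1}\Psi(c,\delta)$
for all $\delta\le1/10$, where $C$ is universal.
\end{theorem}

These are proved in Section~\ref{sec:proof_upper} and
Appendix~\ref{sec:proof_lower}. Together they show that the factor $\log K$ in
the bound of \citet{HR22} should be replaced by $\Ent$, which is $O(\log\log K)$
and can be of that order \citep{CL16}. They also show that the right dependence
on the quantile level is $\pi(1-\pi)$. The additive term in
Theorem~\ref{th:upper} is the usual price of not knowing the smallest gap
\citep{F64}.

No formula in the gaps alone can describe every instance. The instance in
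Theorem~\ref{th:lower} has all suboptimal arms supported on $\{0,2\}$. Move the
two atoms of arm $j$ to $-1/j$ and $j$. The gaps at $x=0$ are unchanged, but one
observation now reveals $j$, after which $\tau$ can be a likelihood ratio test
tuned to $d_j$. By Theorem~\ref{th:main}, the complexity drops to
$O(H\log(1/\delta))$. The one-sample complexity $\Vcal$ accounts for all such
information about which test to run.

\section{Proofs}\label{sec:proofs}

The letter $C$ denotes universal constants which may change from line to line.
If $b\in(0,1)$, $\beta\le4^{-4/b}$ and $k\ge8/b$, then
\begin{equation}\label{eq:vote}
\P\big(\Bin(k,\beta)\ge bk/2\big)\le2^k\beta^{bk/2}\le2^{-k}\beta,
\qquad
\P\big(\Bin(k,b)<bk/2\big)\le e^{-bk/8},
\end{equation}
by a union bound and the Chernoff bound. This lets us upgrade constant power to
power one.

\begin{lemma}\label{lem:amplify}
Let $\tau$ be a level-$\beta$ test of $\Hcal$ with $\beta\le4^{-4/b}$, and let
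$u\ge1$ be an integer. There is a level-$2^{-u}\beta$ test $\tau'$ of $\Hcal$
such that $\E_P\tau'\le3\lceil8/b\rceil un$ for every $P$ and $n$ with
$\P_P(\tau\le n)\ge b$.
\end{lemma}

\begin{proof}
For $t\ge1$ put $k_t=\lceil8/b\rceil(u+t)$. Split the stream into $k_t$
interleaved substreams and run an independent copy of $\tau$ on each. Let
$\tau_t$ be the first time at which at least $bk_t/2$ copies have stopped. By
\eqref{eq:vote}, $\tau_t$ has level $2^{-u-t}\beta$ and
$\P_P(\tau_t>k_tn)\le2^{-t}$. Run all the $\tau_t$ on the same data and take
$\tau'=\min_t\tau_t$. Then $\E_P\tau'\le\lceil8/b\rceil(u+2)n$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:direct}}\label{sec:proof_direct}

Call the procedure $A$. At a cost of $m$ samples, we may assume that it samples
every arm at least once. Run $A$ twice independently, reading successive
observations from each arm. The doubled procedure is again symmetric. Let $N_i'$
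and $N_i''$ be the counts of arm $i$ in the two runs, and let
$N_i=N_i'+N_i''$. Unless marked otherwise, probabilities refer to
$(P_1,\dots,P_m)$. We write $\P_{l\leftarrow P}$ when the arm, or tuple of arms,
$l$ is given the distribution $P$. Fix
\[
b_1=e^{-12000},\qquad b_2=b_1/10,\qquad\eta=b_2/8 .
\]

Let $n_i=2^{r_i}$ be the least power of two which is at least $4\E N_i'/\eta$.
Choose a median of $N_i'$, and define the integer $s_i$ by requiring that this
median lie in $(2^{r_i-s_i-1},2^{r_i-s_i}]$. By Markov's inequality,
\begin{equation}\label{eq:scales}
\sum_in_i\le8(N+m)/\eta,\qquad\P(N_i>n_i)\le\eta,\qquad2^{s_i}\ge1/\eta .
\end{equation}
The \emph{weight} of a set $I$ of arms is $n(I)=\sum_{i\in I}n_i$. Call $I$
\emph{homogeneous} if $s_i$ has a common value $s$ on $I$ and the $r_i$,
$i\in I$, are congruent modulo $s+1$.

Until the last paragraph of this subsection, fix a homogeneous $I$. Its
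\emph{classes} are the nonempty sets $G_r=\{i\in I:r_i=r\}$. The \emph{window}
of class $r$ is $(2^{r-s-1},2^r]$. Different classes have disjoint windows.

Let $Y_i$ be the block of the first $n_i$ observations of arm $i$, whether or
not they are all read, and let $X_i$ be an independent copy of $Y_i$. We write
$P_i(x)$ for the density of an i.i.d.\ block $x$ with respect to the appropriate
power of $\sum_iP_i$. For $V\subseteq G_r$, let $P_V$ be the density of
$(Y_i)_{i\in V}$ listed in uniformly random order, with $P_\emptyset=1$. For a
block $x$ of length $2^r$, define the posterior on $G_r$ by
\[
p_r(l\mid x)=\frac{P_l(x)}{\sum_{i\in G_r}P_i(x)},
\]
taken to be uniform where the denominator vanishes.

Let $S_r$ contain each arm of $G_r$ with probability $\rho_r$, independently of
everything else. We choose $\rho_r$ below. Put $U_r=\{i\in S_r:N_i\le2^r\}$. For
$i\in U_r$ define
\[
\Lambda_i(x)=\sum_{l\in U_r}p_r(l\mid x)\,
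\frac{P_{U_r\setminus l}(Y_{U_r\setminus i})}
     {P_{U_r\setminus i}(Y_{U_r\setminus i})}.
\]
This is a likelihood ratio for the data of the other arms. It compares leaving
out a guessed arm $l$ with leaving out the true arm $i$. Call $i\in G_r$
\emph{replaceable} if $i\in U_r$ and $\Lambda_i(X_i)\ge b_1$, and let $e_i$ be
the probability that $i$ is not replaceable.

\begin{lemma}\label{lem:replace}
One can choose $\rho_r$ so that $\sum_{i\in G_r}e_i\le|G_r|/1000$.
\end{lemma}

\begin{proof}
Drop the subscript $r$, and put $g=|G|$ and
$\bar P(x)=g^{-1}\sum_{i\in G}P_i(x)$. We first control $\Lambda_i(Y_i)$ and
then exchange $Y_i$ for $X_i$.

\emph{Step 1.} Condition on $S$. List the blocks $(Y_i)_{i\in U}$ in uniformly
random order as $z=(z_1,\dots,z_k)$, where $k=|U|$, and let $\omega(j)$ be the
arm which produced $z_j$. On the event $\{U=u\}$, no arm of $u$ is read beyond
its block. By symmetry, the probability of this event given the blocks of $u$ is
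a symmetric function $a_u\le1$ of those blocks. Hence $(U,z)$ has density
$a_u(z)P_u(z)$. Given $(U,z)$, the bijection $\omega$ has law and marginals
\[
q(\omega)=\frac{\prod_jP_{\omega(j)}(z_j)}{k!\,P_U(z)},\qquad
q_j(i)=\frac{P_i(z_j)P_{U\setminus i}(z_{-j})}{k\,P_U(z)}.
\]
Since $\sum_{i\in U}q_j(i)=1$, we have
$\lambda_j:=\Lambda_{\omega(j)}(z_j)=p(\omega(j)\mid z_j)/q_j(\omega(j))$. In
particular $\E\sum_j\lambda_j\le g$. Moreover,
\[
\prod_j\frac1{\lambda_j}
=\frac{\prod_jq_j(\omega(j))}{q(\omega)}\cdot
\frac{\prod_j\bar P(z_j)}{P_U(z)}\cdot\frac{g^k}{k!}.
\]
The first factor has conditional mean at most one given $(U,z)$. The second has
mean at most $2^g$, because each value of $U$ contributes at most one. The third
is at most $e^g$. Jensen's inequality gives $\E\sum_j\log(1/\lambda_j)\le2g$.
Since $\log^+(1/\lambda)\le\log(1/\lambda)+\lambda$, it follows that
$\E\sum_j\log^+(1/\lambda_j)\le3g$. By Markov's inequality, for any $\rho$,
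\begin{equation}\label{eq:own}
\sum_{i\in G}\P\big(i\in U,\ \Lambda_i(Y_i)<b_1\big)\le g/4000 .
\end{equation}

\emph{Step 2.} Let $B=\{i\in G:N_i>n_i\}$, so that $U=S\setminus B$. By
\eqref{eq:scales}, the entropy of $B$ is at most $gh(\eta)$, where $h$ is the
binary entropy function. The mutual information $\mathsf I(B;Y_S\mid S)$ is a
polynomial in $\rho$ with values in $[0,gh(\eta)]$. By the chain rule, its
derivative is
\[
\sum_{i\in G}\mathsf I(B;Y_i\mid Y_{S\setminus i},S).
\]
So for some $\rho\in[1-1/4000,1]$, this sum is at most $4000gh(\eta)$. The
blocks are independent, so its $i$th term is the Kullback--Leibler divergence
between the laws of $(S,B,Y_{S\setminus i},Y_i)$ and
$(S,B,Y_{S\setminus i},X_i)$. The event $\{i\in U,\Lambda_i(x)<b_1\}$ is
determined by $(S,B,Y_{S\setminus i},x)$. By the inequalities of Pinsker and
Jensen, replacing $Y_i$ by $X_i$ therefore increases the left side of
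\eqref{eq:own} by at most $g\sqrt{2000h(\eta)}\le g/4000$. Finally,
$\P(i\notin U)\le1/4000+\eta\le2/4000$.
\end{proof}

The next lemma replaces one arm in each of several classes at once. Let $\Rcal$
be a set of $k$ classes. For a tuple
$i=(i_r)\in\prod_{r\in\Rcal}G_r$, let $E(i)$ be the event that the decision of
the first run, together with $(N'_{i_r},N''_{i_r})_{r\in\Rcal}$, lies in some
fixed set which does not depend on $i$.

\begin{lemma}\label{lem:change}
Let $P$ be one of $P_1,\dots,P_m$. For $r\in\Rcal$ and $i\in G_r$, let
$f_i\ge0$ be functions of two blocks of length $2^r$ such that
\begin{equation}\label{eq:dominated}
\sum_{i\in G_r}f_i(x,z)P_i(x)P_i(z)\le P(x)P(z).
\end{equation}
Define the probability vectors $\bar p_r(l)=\int p_r(l\mid x)P(x)\,dx$. Then
\[
\E\sum_i\one_{E(i)}\prod_{r\in\Rcal}
f_{i_r}(X_{i_r},Y_{i_r})\one\{i_r\text{ is replaceable}\}
\le b_1^{-k}\sum_l\P_{l\leftarrow P}(E(l))\prod_{r\in\Rcal}\bar p_r(l_r),
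\]
where both sums are over $\prod_{r\in\Rcal}G_r$.
\end{lemma}

\begin{proof}
Condition on the sets $S_r$. Fix sets $u_r\subseteq S_r$ and mark one arm
$i_r\in u_r$ for each $r\in\Rcal$. Suppose the marked arm has block $z_r$ and the
other arms of $u_r$ have the list of blocks $y_r$. Let $a_u(z,y)$ be the
conditional probability that $E(i)$ holds and $U_r=u_r$ for all $r\in\Rcal$. On
this event no arm of any $u_r$ is read beyond its block, so $a_u$ does not depend
on the distributions of these arms. By symmetry, it depends neither on which
arms are marked nor on the order within each $y_r$.

Now bound each indicator of replaceability by
$\one\{i_r\in U_r\}\Lambda_{i_r}(X_{i_r})/b_1$. The integrand is symmetric in
$y_r$, so we may take the density of $y_r$ to be $P_{u_r\setminus i_r}$, which
cancels the denominator of $\Lambda_{i_r}$. Thus $b_1^k$ times the left side is
at most
\[
\sum_u\sum_{i\in\prod u_r}\int a_u(z,y)\prod_r\Big[
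f_{i_r}(x_r,z_r)P_{i_r}(x_r)P_{i_r}(z_r)
\sum_{l_r\in u_r}p_r(l_r\mid x_r)P_{u_r\setminus l_r}(y_r)\Big]dx\,dy\,dz .
\]
Summing over $i$ with \eqref{eq:dominated} and integrating over $x$ bounds this
by
\[
\sum_u\sum_{l\in\prod u_r}\Big(\prod_r\bar p_r(l_r)\Big)
\int a_u(z,y)\prod_rP(z_r)P_{u_r\setminus l_r}(y_r)\,dy\,dz .
\]
The last integral equals
$\P_{l\leftarrow P}(E(l),\ U_r=u_r\text{ for all }r\in\Rcal)$. Sum over $u$.
\end{proof}

We can now show that the scale of an arm can be recognized from its own data.
Write $P_i(x,z)=P_i(x)P_i(z)$. For a constant $\kappa$, let $\Gamma_r$ be the set
of pairs $(x,z)$ of blocks of length $2^r$ satisfying
\[
\sum_{j\in I:\,r_j>r}n_jP_j(x,z)\le\kappa\,2^r\sum_{i\in G_r}P_i(x,z).
\]

\begin{lemma}\label{lem:scale}
If $\kappa$ is a sufficiently large universal integer, then
\[
\sum_{i\in I}n_i\,\P\big((X_i,Y_i)\in\Gamma_{r_i}\big)\ge0.22\,n(I).
\]
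\end{lemma}

\begin{proof}
Call an arm \emph{clean} if it is replaceable and both $N_i'$ and $N_i''$ lie in
the window of its class. With probability at least $1/4$, both counts are at
least their median, and a replaceable arm has $N_i\le n_i$. So
Lemma~\ref{lem:replace} gives
\begin{equation}\label{eq:clean}
\sum_{i\in I}n_i\,\P(i\text{ is clean})\ge0.249\,n(I).
\end{equation}

We charge data outside $\Gamma_r$ to the arms of higher classes. For $j\in I$
and a class $r<r_j$, put
\[
f_{jr}(x,z)=\frac{n_jP_j(x,z)\,\one\{(x,z)\notin\Gamma_r\}}
{\sum_{j'\in I:\,r_{j'}>r}n_{j'}P_{j'}(x,z)},\qquad
D_{jr}=\frac{n_j}{\kappa2^r},
\]
with $f_{jr}=0$ on $\Gamma_r$. Then $\sum_jf_{jr}$ is the indicator of the
complement of $\Gamma_r$, and
\begin{equation}\label{eq:charge}
D_{jr}^{-1}f_{jr}(x,z)\sum_{i\in G_r}P_i(x,z)\le P_j(x,z).
\end{equation}
Let $T_{jr}=D_{jr}^{-1}\sum_{i\in G_r}f_{jr}(X_i,Y_i)$, and let $Z_{jr}$ be the
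same expression with the sum restricted to clean arms. By \eqref{eq:charge},
$\mu_{jr}:=\E T_{jr}\le1$. By independence, $\Var T_{jr}\le\mu_{jr}/D_{jr}$.

Fix $j$ and omit it from the notation. Let $\Rcal$ be any set of $k$ classes
below $r_j$. Apply Lemma~\ref{lem:change} with $P=P_j$, with the functions
$f_r/D_r$, and with $E(i)$ the event that both counts of each $i_r$ lie in
window $r$. Under $\P_{l\leftarrow P_j}$, the $k$ arms $l_r$ have the same
distribution. In each run, the $k!$ ways of matching them to the disjoint
windows are therefore equally likely and mutually exclusive. The two runs are
independent, so
\begin{equation}\label{eq:factorial}
\E\prod_{r\in\Rcal}Z_r\le\frac{b_1^{-k}}{(k!)^2}.
\end{equation}

We next turn \eqref{eq:factorial} into a bound on $\sum_r\E Z_r$. With
$\zeta=1/1000$,
\begin{equation}\label{eq:split}
Z_r\le\zeta\mu_r+2\mu_r\one\{Z_r>\zeta\mu_r\}+(T_r-2\mu_r)_+ .
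\end{equation}
Classes with $\mu_r=0$ contribute nothing. For the others, the inequality
$(y-\mu)_+\le y^2/(4\mu)$ shows that the last term has mean at most $1/(4D_r)$.
The block lengths of distinct classes differ by a factor of at least
$2^{s+1}\ge2/\eta$, so $\sum_r1/D_r\le\kappa\eta$.

For the middle term, fix $\mu\in\{1,1/2,1/4,\dots\}$. Suppose there are $M\ge1$
classes with $\mu_r\in(\mu/2,\mu]$, and let $J$ count those among them with
$Z_r>\zeta\mu_r$. For $k=\lceil\zeta M\rceil$, a union bound, Markov's
inequality and \eqref{eq:factorial} give
\[
\P(J\ge k)\le\binom Mk\Big(\frac2{\zeta\mu b_1}\Big)^k\frac1{(k!)^2}
\le\Big(\frac{2e^3}{\zeta^4b_1\mu M^2}\Big)^k .
\]
Put $C_1=2e^3/(\zeta^5b_1)$. If $\mu M^2\ge C_1$, this probability is at most
$\zeta$, and so $\E J\le2\zeta M$. Otherwise $J\le M\le\sqrt{C_1/\mu}$. In either
case, the middle terms of these $M$ classes have total mean at most
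$4\zeta\mu M+2\sqrt{C_1\mu}$. Note that $\mu M$ is at most twice the sum of
their $\mu_r$. Summing over $\mu$ and using \eqref{eq:split}, we obtain
\[
\sum_{r<r_j}\E Z_{jr}\le9\zeta\sum_{r<r_j}\mu_{jr}+7\sqrt{C_1}+\kappa\eta/4 .
\]

Multiply by $n_j/\kappa$ and sum over $j\in I$. Since
$n_j/(\kappa D_{jr})=2^r$, we have $\sum_{j,r}n_j\mu_{jr}/\kappa\le n(I)$, and
we obtain
\[
\sum_{i\in I}n_i\,\P\big(i\text{ is clean},\ (X_i,Y_i)\notin\Gamma_{r_i}\big)
\le\Big(9\zeta+\frac{7\sqrt{C_1}}\kappa+\frac\eta4\Big)n(I).
\]
For large $\kappa$ this is at most $0.02\,n(I)$. Subtract it from
\eqref{eq:clean}.
\end{proof}

Put $b_3=b_2/(40(200\kappa+1))$ and $\beta_0=4^{-4/b_3}$.

\begin{lemma}\label{lem:tenth}
There are a level-$2^{-2^s}\beta$ test $\tau_I$ of $\Hcal$ and a set
$I'\subseteq I$ with $n(I')\ge n(I)/10$ such that
$\P_{P_i}(\tau_I\le6n_i)\ge b_3$ for all $i\in I'$.
\end{lemma}

\begin{proof}
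The test uses fresh observations at every step.
\begin{enumerate}
\item Draw $J$ uniformly from $\{1,\dots,200\kappa+1\}$. Visit the classes in
increasing order. At class $r$, draw two blocks of length $2^r$ and declare a
\emph{hit} if the pair lies in $\Gamma_r$. Continue until the $J$th hit.
\item If that hit occurs at class $r$, draw a block $x$ of length $2^r$ and then
an arm $l\sim p_r(\cdot\mid x)$.
\item Perform $2^s$ trials. Each trial runs $A$ with the stream in the place of
arm $l$ and with the other arms simulated. It succeeds if $A$ accepts after
using at most $2^{r-s}$ observations of the stream, and it is cut off if $A$
asks for more. Stop if at least $b_22^s/2$ trials succeed.
\end{enumerate}
In all other cases the test never stops. Under a member of $\Hcal$, given $l$,
the trials succeed independently with probability at most $\beta$. Since
$2^s\ge8/b_2$, the level follows from \eqref{eq:vote}.

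When the stream has distribution $P_i$, let $h_i$ be the sum of the
probabilities of a hit over the classes below $r_i$. The definition of
$\Gamma_r$ gives $\sum_{i\in I}n_ih_i\le\kappa\,n(I)$. Let $I'$ be the set of
arms with
\[
\P\big((X_i,Y_i)\in\Gamma_{r_i}\big)\ge1/10,\qquad h_i\le100\kappa,\qquad
e_i\le1/10 .
\]
By Lemma~\ref{lem:scale}, the first condition holds on a set of weight at least
$0.12\,n(I)$. Each of the other two fails on a set of weight at most
$0.01\,n(I)$. Hence $n(I')\ge n(I)/10$.

Let the stream have distribution $P_i$ with $i\in I'$, and put $r=r_i$. With
probability at least $1/2$, the lower classes would produce at most $200\kappa$
hits. So the $J$th hit occurs at class $r$ with probability at least
$1/(20(200\kappa+1))$.

Let $E(l)$ be the event that the first run accepts and $N_l'\le2^{r-s}$. Then
$a_l:=\P_{l\leftarrow P_i}(E(l))$ is the success probability of a trial. The
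probability that $E(i)$ holds and $i$ is replaceable is at least
$1/2-1/5-1/10=1/5$. Apply Lemma~\ref{lem:change} with $\Rcal=\{r\}$, $P=P_i$,
$f_i=1$, and all other functions zero. It gives
$\sum_l\bar p_r(l)a_l\ge b_1/5=2b_2$. Thus step 2 picks an arm with $a_l\ge b_2$
with probability at least $b_2$. Step 3 then stops with probability at least
$1/2$, by \eqref{eq:vote}. The three steps use at most $4n_i+n_i+n_i$
observations.
\end{proof}

To finish, let $I$ be an arbitrary set of arms. It splits into homogeneous sets,
at most $s+1$ of them for each $s\ge1$. Run the tests of Lemma~\ref{lem:tenth}
for all these sets on the same stream, and stop when one of them stops. Since
$\sum_{s\ge1}(s+1)2^{-2^s}<1$, the conclusion of Lemma~\ref{lem:tenth} holds for
$I$, with level $\beta$. Now put $I_1=\{1,\dots,m\}$ and
$I_{u+1}=I_u\setminus I_u'$, until no arms remain. Apply
Lemma~\ref{lem:amplify} to $\tau_{I_u}$ with parameters $b_3$ and $u$, and let
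$\tau$ be the minimum of the resulting tests. It has level $\beta$, and by
\eqref{eq:scales},
\[
\sum_i\E_{P_i}\tau\le C\sum_{u\ge1}u\,n(I_u')
\le C\,n(I_1)\sum_{u\ge1}u\,(0.9)^{u-1}\le C(N+m).
\]
This completes the proof. \qed

\subsection{Proof of Theorem~\ref{th:main}}\label{sec:proof_main}

\paragraph{Upper bound.}
Take $x,\sigma,\tau$ as in Definition~\ref{def:V}, with finite cost $V$. Let
$\tau^{(t)}$ be the time needed to complete $t+1$ successive independent runs of
$\tau$, and define $\sigma^{(t)}$ likewise. Both have level $\delta^{t+1}$. In
attempt $t=1,2,\dots$, cycle through the arms, running $\tau^{(t)}$ on each,
until it has stopped on all but one arm $a$. Then run $\sigma^{(t)}$ on fresh
samples from $a$, and output $a$ if it stops. Abandon the attempt if it needs
more than $8(t+1)V$ samples.

Consider any instance, and let arm $j$ maximize $\theta^-$. If the output $a$ is
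not optimal, then $\theta^+$ of arm $a$ is less than $\theta^-$ of arm $j$. So
$j\ne a$, and either $\theta^->x$ for arm $j$ or $\theta^+<x$ for arm $a$. In the
first case $\tau^{(t)}$ has stopped falsely on the fixed arm $j$. In the second,
$\sigma^{(t)}$ has stopped falsely. The total error probability is at most
$\sum_t2\delta^{t+1}\le\delta/2$.

On any relabeling of $\nu$, the test $\tau^{(t)}$ never stops on the best arm,
except with probability $1/100$. The best arm then receives no more samples in
the cycling phase than all the other arms together. The attempt thus needs a
number of samples bounded by a variable of mean at most $2(t+1)V$. So each
attempt is abandoned with probability at most $1/2$, and
$\E T\le\sum_t8(t+1)V2^{1-t}=48V$.

\paragraph{Lower bound.}
Take a $\delta$-correct algorithm with finite average cost $N$ on $\nu$, and let
it begin with a uniformly random relabeling. With probability at least $4/5$, it
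outputs arm $1$ after at most $10N$ samples. The arms are first touched, by
being sampled or output, in a uniformly random order. Hence
$4/5\le(10N+1)/K$, which gives $K\le34N$.

Cut the algorithm off after $\lceil10N\rceil$ samples and run it $t$ times
independently. \emph{Accept} if at least $2t/3$ runs output arm $1$. This takes
at most $n=t\lceil10N\rceil$ samples and is symmetric in arms $2,\dots,K$. Put
$\beta=\delta^{t/6}$. For a large enough universal $t$, we have
$\beta\le\min\{\delta,\beta_0\}$ and the following three properties.
\begin{enumerate}
\item[(a)] On $\nu$, the acceptance probability is at least $0.99$.
\item[(b)] On any instance where arm $1$ is not optimal, it is at most
$2^t\delta^{2t/3}\le\beta^2$.
\item[(c)] If some arm $j\ge2$ of $\nu$ is given the distribution $\nu_1$, it is
at most $e^{-t/18}\le\beta_0$. Indeed, each run then outputs arm $1$ with
probability at most $1/2$, by symmetry.
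\end{enumerate}

We next extract a threshold. For $j\ge2$ and $R\in\Pcal$, let $a_{j,R}(y)$ be
the acceptance probability when arm $1$ supplies the block $y$ of length $n$,
arm $j$ has distribution $R$, and the other arms are as in $\nu$. For $x\in\R$,
let $\Ccal_x$ be the convex hull of the functions $a_{j,R}$ with
$\theta^-(R)\ge x$. Call $x$ \emph{certifiable} if $\nu_1^n(a>\beta)\ge1/10$ for
some $a\in\Ccal_x$. Let $x^*\in[-\infty,\infty]$ be the supremum of the
certifiable values.

\emph{The test $\sigma$.} If $x^*=-\infty$, take $\sigma=1$. Otherwise, choose
certifiable $x_i\to x^*$ with witnesses $a_i$, and put
$\phi_i=\one\{a_i>\beta\}$. By (b) and Markov's inequality,
$\int\phi_i\,dP^n\le\beta$ for every $P\in\Pcal$ with $\theta^+(P)<x_i$. By weak
compactness in $L^2(\nu_1^n)$ and Mazur's lemma, there are finite convex
combinations $\psi_i$ of $\phi_i,\phi_{i+1},\dots$ which converge
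$\nu_1^n$-almost surely. Put $\psi=\liminf_i\psi_i$. Then
$\int\psi\,d\nu_1^n\ge1/10$, while Fatou's lemma gives $\int\psi\,dP^n\le\beta$
whenever $\theta^+(P)<x^*$. Stopping at time $n$ with probability $\psi$, and
otherwise never, is thus a level-$\beta$ test of $\{\theta^+<x^*\}$.
Lemma~\ref{lem:amplify} turns it into a level-$\delta$ test $\sigma$ with
$\E_{\nu_1}\sigma\le Cn$.

\emph{The test $\tau$.} The set $\Ccal=\bigcup_{x>x^*}\Ccal_x$ is convex. The set
$\mathcal S$ of functions $s$ with $0\le s\le1$ and $\int s\,d\nu_1^n\ge9/10$ is
convex and weakly compact in $L^2(\nu_1^n)$. For every $a\in\Ccal$, the function
$s=\one\{a\le\beta\}$ lies in $\mathcal S$ and satisfies
$\int sa\,d\nu_1^n\le\beta$. For a separately continuous bilinear function on two
convex sets, one of them compact, the minimax theorem \citep{S58} allows the
minimum and supremum to be exchanged. So a single $s\in\mathcal S$ satisfies
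$\int sa\,d\nu_1^n\le\beta$ for all $a\in\Ccal$.

Define a symmetric procedure on arms $2,\dots,K$ as follows. Simulate a block
$y\sim\nu_1^n$ for arm $1$ and run the procedure above. If it accepts, accept
with probability $s(y)$. By (a), this accepts $(\nu_2,\dots,\nu_K)$ with
probability at least $0.89$. It satisfies condition (ii) of
Theorem~\ref{th:direct} for $\{\theta^->x^*\}$ at level $\beta$, by the choice
of $s$, and for $\{\nu_1\}$ at level $\beta_0\le1/10$, by (c). Let $\tau$ be the
maximum of the two tests supplied by that theorem. Then $(x^*,\sigma,\tau)$ is
admissible in Definition~\ref{def:V}, and its cost is at most $C(n+K)\le CN$.
\qed

\subsection{Proof of Theorem~\ref{th:upper}}\label{sec:proof_upper}

Suppose $|p-\pi|\le v$, $0<w\le v$ and $n\ge5vw^{-2}\log(1/\alpha)$. Since
$p(1-p)\le2v$, Bernstein's inequality gives
\begin{equation}\label{eq:bernstein}
\P\big(\Bin(n,q)\ge n(p+w)\big)\le\alpha\ \text{ if }q\le p,\qquad
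\P\big(\Bin(n,q)\le n(p-w)\big)\le\alpha\ \text{ if }q\ge p .
\end{equation}
We analyze the basic algorithm first. Steps 1 and 2 do not use the data of
step~3, so we may regard them as performed for all $t$.

\paragraph{Correctness.}
Call a recorded value \emph{valid} if it is at most the
$(\pi+\epsilon)$-quantile of its arm. By \eqref{eq:bernstein}, all recorded
values are valid except with probability $\sum_t\gamma/t^2\le2\gamma$. Condition
on steps 1 and 2 of all rounds, and assume validity. The leaders and the
nondecreasing thresholds $x_t$ are now fixed.

Consider a round $t$ whose leader is not $\epsilon$-optimal. Let $\ell_k$ be the
number of levels $r\ge1$ with $F_k(x_t)\le\pi-\epsilon+w_r$. Call arm $k$
\emph{hard} if $4^{\ell_k}>2^t$, and \emph{easy} otherwise. Let $h$ be the number
of hard arms other than the leader, and put
\[
s=2^{-t}\sum_{k\text{ easy}}4^{\ell_k}.
\]
Some arm other than the leader has $F_k(x_t)<\pi-\epsilon$, so $h\ge1$.

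The levels actually performed satisfy $\sum_rm_r4^r\le2^t$, and hence
$\sum_r\alpha_r\le\gamma$. Call a removal of arm $k$ at a level $r\le\ell_k$
\emph{premature}. By \eqref{eq:bernstein}, it has conditional probability at most
$\alpha_r$. Every removal of a hard arm is premature.

Suppose some levels are selected, each on the basis of the past, so that their
$\alpha_r$ always sum to at most $b$. Then, for every set $J$ of arms,
\begin{equation}\label{eq:product}
\P(\text{all arms of $J$ are removed prematurely at selected levels})\le b^{|J|}.
\end{equation}
This follows by backward induction over the finitely many levels, using
conditional independence within a level and the identity
$\sum_{J'\subseteq J}\alpha^{|J'|}(b-\alpha)^{|J\setminus J'|}=b^{|J|}$.

Let $q_t$ be the probability that step 3 of this round produces an output. By
\eqref{eq:product}, $q_t\le\gamma^h$. We need two further bounds.

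The first is useful for small $s$. By \eqref{eq:product} with $b=t^{-4/h}$, the
probability that all $h$ hard arms are removed at levels with $\bar m_r\le2h$ is
at most $t^{-4}$. To handle the other levels, let $S$ be the sum, over levels
performed, of $4^r$ times the number of active easy arms. An easy arm survives
each level $r\ge\ell_k+3$ with conditional probability at most
$\alpha_r\le1/100$, so $\E S\le C2^ts$. If $\bar m_r>2h$, then $m_q4^q>2h4^r$
for some $q\le r$. At least half the active arms at level $q$ are then easy, so
$h4^r<S$. The levels with $\bar m_r>2h$ therefore have
$\sum m_r4^r\le S+4S/3$, and their $\alpha_r$ sum to at most $3S/2^t$. A union
bound over the hard arms gives $q_t\le t^{-4}+Chs$.

The second is useful for large $s$. Suppose there is an output. An easy arm
removed after level $\ell_k$ contributes at least $4^{\ell_k}$ to
$\sum_rm_r4^r$, so such arms contribute at most one to $s$. The leader also
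contributes at most one. The contribution $Y$ of the prematurely removed easy
arms is thus at least $s-2$. Expand $e^Y$ as a product over arms, and use
\eqref{eq:product} together with $e^y-1\le2y$ on $[0,1]$. This gives
$\E e^Y\le e^{2\gamma s}$, and so $q_t\le e^{2-s/2}\le C/s$.

Combining the three bounds, and using $\min\{y,y'\}\le\sqrt{yy'}$,
\[
q_t\le\gamma^{h/2}\Big(t^{-2}+\sqrt{Ch\min\{s,1/s\}}\Big).
\]
Each $\ell_k$ is nonincreasing in $t$, so the set of hard arms shrinks as $t$
grows. Among rounds with a given $h$, this set has size $h$ or $h+1$, and so it
takes at most two values. While it is unchanged, $s$ falls by a factor of at
least two per round. The rounds with a given $h$ therefore have
$\sum_tq_t\le C\sqrt h\,\gamma^{h/2}$. Summing over $h\ge1$, the error
probability is at most $2\gamma+C\sqrt\gamma$, which is at most $\delta$ for
small $b_0$. A union bound over copies shows that the full algorithm is also
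$\delta$-correct.

\paragraph{Sample complexity.}
Put $\Phi=\Psi(c,\delta)+c_{\max}\log\log(vc_{\max})$. Let $t$ be the first round
with $M:=2^t/v\ge C_2\Phi$, for a large universal $C_2$. We show that the basic
algorithm stops by this round with probability at least $3/4$. Since
$t=\log_2(vc_{\max})+\log_2(M/c_{\max})$, the ratio
\begin{equation}\label{eq:small}
\frac{\Psi(c,\delta)+H\log(e+M/H)+c_{\max}\log t}M
\end{equation}
tends to zero as $C_2\to\infty$, uniformly in all parameters.

We use one cost estimate twice. Put $r_k=\lceil\log_2(v/d_k)\rceil+3$, so that
$4w_r\le d_k/2$ for $r\ge r_k$. Let $\varphi(y)=y\log(e+M/y)$ and
$\varphi(0)=0$. We claim that, for any random counts $m_r$,
\begin{equation}\label{eq:cost}
\E m_r\le2\sum_k100^{-(r-r_k)_+}\text{ for all }r
\ \Longrightarrow\
\sum_r\E\varphi\Big(\frac{m_r4^r}v\Big)\le CH\Big(\Ent+\log\Big(e+\frac MH\Big)\Big).
\end{equation}
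Indeed, let $H_q'=\sum_{k:r_k=q}c_k$. The hypothesis gives
$\E m_r4^r/v\le C\sum_q2^{-|r-q|}H_q'$. The function $\varphi$ is increasing,
concave and subadditive, and
$\varphi(\lambda y)\le\lambda\log(e/\lambda)\varphi(y)$ for $\lambda\le1$. By
Jensen's inequality, the sum in \eqref{eq:cost} is at most
$C\sum_q\varphi(H_q')$. Each dyadic group of costs meets at most two values of
$r_k$, so $\sum_qH_q'\log(H/H_q')\le H(\Ent+\log2)$. This proves the claim.

Let $a$ and $x$ witness the gap vector, and write $d_{\min}=\min_kd_k$. We
distinguish two cases.
\begin{itemize}
\item \emph{Case 1:} $\Delta_j>\epsilon$ for all $j\ne a$. Put $x'=x$.
\item \emph{Case 2:} otherwise. Then $d_{\min}=\epsilon$, and we put
$x'=\max\{x,Q_a(\pi-\epsilon/2)\}$.
\end{itemize}
Let $D=(-\infty,x]$ if $x'=x$, and $D=(-\infty,x')$ otherwise. Then
$\nu_a(D)\le\pi$ and $\nu_j(D)\ge\pi+\Delta_j$ for $j\ne a$. A sample
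$p$-quantile lies in $D$ exactly when the empirical mass of $D$ is at least $p$.

\emph{Search.} The values of $\alpha$ in the completed batches of arm $a$ sum to
at most $1/100$, because every completed batch at level $r$ uses at least $4^r/v$
of the budget. So, by \eqref{eq:bernstein}, the index of $a$ stays outside $D$
with probability at least $0.99$. As long as it does, no arm with index in $D$ is
chosen.

Call arm $j$ \emph{poor} if $\nu_j(D)\ge\pi+d_j/2$. At each level $r\ge r_j$, the
index of a poor arm falls in $D$ with conditional probability at least $0.99$.
Let $m_r$ count the poor arms which reach level $r$ before the index of $a$
enters $D$. These counts satisfy the hypothesis of \eqref{eq:cost}. The $i$th
poor arm to reach a level is at least the $i$th arm to do so, and
$\sum_{i\le m}\log(m/i)\le m$. Hence these arms use at most $C\varphi(m_r4^r/v)$
samples at level $r$. By \eqref{eq:small} and \eqref{eq:cost}, the candidate is
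poor with probability at most $0.02$.

\emph{Bound.} Suppose the candidate $k$ is not poor. In Case 1 it is $a$. In
Case 2, either $k=a$ or $d_k=\epsilon$. In both cases
$\nu_k(D)\le\pi+\epsilon-d_{\min}/2$. By \eqref{eq:small}, $2w\le d_{\min}/2$. So
a value is recorded, and it lies outside $D$ except with probability $\gamma$.
Assume that it does, and that all recorded values are valid. Then $x_t\ge x'$,
so $F_j(x_t)\ge\pi-\epsilon+d_j$ for every $j\ne a$. In Case 1 the leader must be
$a$, since $Q_j(\pi+\epsilon)\le x<x_t$ for $j\ne a$. In Case 2 we have
$F_a(x_t)\ge\pi-\epsilon+d_{\min}/2$.

\emph{Certify.} Let step 3 run without its budget, and put $q=\max_kr_k$. By
\eqref{eq:bernstein}, an active arm $j\ne a$ survives each level $r\ge r_j$ with
conditional probability at most $1/100$. If $a$ is active, the same holds for it
at levels $r\ge q$. So the hypothesis of \eqref{eq:cost} holds. The number of
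samples used is at most
\[
C\sum_r\Big[\frac{m_r4^r}v\log\frac1\gamma+\varphi\Big(\frac{m_r4^r}v\Big)
+\frac{4^r}v\,\frac{m_r}{\bar m_r}\log t\Big].
\]
The first two terms have total mean at most
$C(\Psi(c,\delta)+H\log(e+M/H))$. In the third, $m_r/\bar m_r\le1$ always. For
$r>q$, the bound $\bar m_r\ge4^{q-r}m_q$ gives
$\E[m_r/\bar m_r]\le(4/100)^{r-q}$. The third term thus has total mean at most
$Cc_{\max}\log t$. By \eqref{eq:small} and Markov's inequality, the step
finishes within its budget with probability at least $0.99$.

Altogether, the basic algorithm stops within $C\Phi$ samples with probability at
least $0.97-3\gamma\ge3/4$. Replacing $\delta$ by $\delta2^{-i}$ multiplies
$\Phi$ by at most $i+1$. So copy $i$ stops by overall time $C2^ii\Phi$ with
probability at least $3/4$, independently of the other copies. Therefore
$\E T\le C\Phi\sum_i4^{1-i}2^ii\le C\Phi$. \qed

\appendix

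\section{Additional proofs}\label{sec:additional}

\subsection{Proof of Proposition~\ref{prop:entropy}}\label{sec:proof_entropy}

We may assume that $\alpha_j:=\E_{P_j}\tau/c_j$ is finite for every $j$. Write
$\kl$ for the Bernoulli divergence. For an event $E\subseteq\{\tau<\infty\}$
determined by $\tau$, Wald's identity and data processing, applied at
$\tau\wedge n$ with $n\to\infty$, give
\[
\alpha_j\ge\E_{P_j}\tau\cdot\KL(P_j\|R)\ge\kl\big(\P_{P_j}(E),\P_R(E)\big).
\]
The choice $E=\{\tau<\infty\}$ yields $\alpha_j\ge\log(1/\delta)\ge2$.

By Pinsker's inequality, $\P_{P_j}(\tau\le c_j/8)\le\delta+1/4$. With Markov's
inequality, the event $E_j=\{c_j/8<\tau\le4\alpha_jc_j\}$ thus has
$\P_{P_j}(E_j)\ge2/5$. Hence
$\alpha_j\ge\frac25\log(1/\P_R(E_j))-\log2$, and so
$\P_R(E_j)\ge e^{-4\alpha_j}$. For integers $r$, define
\[
u_r=\tfrac13\,\E_R\big[2^{-|r-\lfloor\log_2\tau\rfloor|}\,\one\{\tau<\infty\}\big],
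\]
so that $\sum_ru_r\le1$. For $r(j)=\lfloor\log_2c_j\rfloor$, restricting the
expectation to $E_j$ gives
$u_{r(j)}\ge e^{-4\alpha_j}/(24\alpha_j)\ge e^{-6\alpha_j}$. By Gibbs'
inequality,
\[
6\sum_jc_j\alpha_j\ge\sum_rH_r\log(1/u_r)\ge H\Ent .
\]
Adding $\sum_jc_j\alpha_j\ge H\log(1/\delta)$ completes the proof. \qed

\subsection{Proof of Theorem~\ref{th:lower}}\label{sec:proof_lower}

Let $\nu_1$ put mass $\pi-2d_1$ at $-1$ and the rest at $1$. For $j\ge2$, let
$\nu_j$ put mass $\pi+d_j$ at $0$ and the rest at $2$. The choices $a=1$ and
$x=0$ show that $\Delta$ is a gap vector. Since $\theta^\pm(\nu_1)=1$ and
$\theta^\pm(\nu_j)=0$, only arm $1$ is $\epsilon$-optimal. By
Theorem~\ref{th:main}, it suffices to bound $\Vcal$ from below.

Let $(x,\sigma,\tau)$ have finite cost. Then $\nu_1$ is not in the null of
$\sigma$ and $\nu_2$ is not in the null of $\tau$, so $0\le x\le1$. The null of
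$\sigma$ therefore contains the distribution $R_1$ with mass $\pi+d_1$ at $-1$
and the rest at $1$. The null of $\tau$ contains the distribution $R$ with mass
$\pi-2\min_kd_k$ at $0$ and the rest at $2$. The inequality
$\kl(p,q)\le(p-q)^2/(q(1-q))$ gives
\[
\KL(\nu_1\|R_1)\le18/c_1,\qquad\KL(\nu_j\|R)\le18/c_j\quad(j\ge2).
\]
Apply Proposition~\ref{prop:entropy} to $\sigma$ and to $\tau$, with costs
$c_k/32$. The total cost is at least
\[
\frac1{224}\Big(c_1\log\frac1\delta+\Psi\big((c_2,\dots,c_K),\delta\big)\Big).
\]
Including the coordinate $c_1$ in the entropy increases $H\Ent$ by at most
$H\log2\le H\log(1/\delta)$. Hence $\Vcal(\nu,\delta)\ge\Psi(c,\delta)/448$. \qed

\end{document}
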